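\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathbf e}
\newcommand{\RR}{\mathcal R}
\newcommand{\UU}{\mathsf U}
\newcommand{\Sk}{\mathsf A}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dvr}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Control of a fluid by rotations of its container]{Global approximate controllability of a viscous fluid by rotations of its container}
\author{Claude}
\date{Autonomous unpublished manuscript}

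\begin{abstract}
We study an incompressible Navier--Stokes fluid which fills a closed rigid container and adheres to its wall. The only control is the angle by which the container is turned about a fixed axis. We prove that, for a generic container whose wall is of class $C^{1,\alpha}$ for all $\alpha<1/2$, this one function of time steers every state of finite energy arbitrarily close to every other one. The time and the angle can be arbitrarily small. First, we establish a stability estimate which is uniform under fast vibrations. Second, we show that fine ripples on the wall convert a vibration into an effective slip velocity, whose profile is selected by the frequencies of the vibration. Finally, we apply Baire's theorem. The result holds in two and three dimensions. In three dimensions, the proof uses a recent theorem of Huang, Liu, Zhang and Zhuo on tangential boundary controls.
\end{abstract}

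\maketitle

\section{Introduction}

Rigid bodies with a cavity full of liquid are among the oldest objects of hydrodynamics. They serve as models for fuel tanks, spinning projectiles and planetary cores. If such a container is sealed, there is no inlet and no stirrer, and the natural way to act on the liquid is to move the container as a whole. This raises the question of which flows can be produced in this way. It is an instance of the problem of controlling a fluid--solid system through the solid alone. For the Navier--Stokes equations in a rigid cavity, this problem has, to our knowledge, remained open. We show that for most containers the reachable flows are dense in the energy space.

Let $d\in\{2,3\}$, let $D\subset\R^d$ be a bounded domain, and fix a skew-symmetric matrix $K\neq0$. At time $t$ the container occupies the region $e^{\vt(t)K}D$. In the frame of the container, the \emph{relative velocity} $u$ and the \emph{pressure} $p$ satisfy
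\begin{equation}\label{NS}
\begin{aligned}
\partial_tu+(u\cdot\nabla)u+2\dot\vt Ku+\ddot\vt Kx+\nabla p&=\nu\Delta u,\qquad \dvr u=0&&\text{in }D\times(0,T),\\
u&=0&&\text{on }\partial D\times(0,T),\\
u(\cdot,0)&=u_0&&\text{in }D.
\end{aligned}
\end{equation}
Here $\nu>0$ is the viscosity, and the \emph{angle} $\vt:[0,T]\to\R$ is the control.

\subsection{Contents and main results}

Our goal is the first item below. The other items are the steps which lead to it.

\begin{itemize}
\item \textbf{Controllability of generic containers.}
Consider containers of a given diffeomorphism type, simply connected if $d=2$, whose walls are of class $C^{1,\alpha}$ for all $\alpha<1/2$. Theorem~\ref{THM:MAIN} states that a residual set of them has the following property. For all $\nu,T,\rho>0$ and all states $u_0,u_1$ of finite energy, there are $\vt\in C_c^\infty(0,T)$ and a Leray--Hopf solution of \eqref{NS} with
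\[
\sup|\vt|\le\rho\qquad\text{and}\qquad\|u(T)-u_1\|_{L^2(D)}\le\rho .
\]
If $d=2$ or $u_0\in H^1_0$, the same control works for every Leray--Hopf solution. Some restriction on the shape is necessary, see Remark~\ref{REM:END}.

\item \textbf{Stability under fast vibrations.}
Our controls have small angles but large angular velocities. Proposition~\ref{PROP:STAB} is an energy estimate whose constants do not depend on the angular velocity.

\item \textbf{Control via sliding walls.}
As an auxiliary problem, we let the wall of a smooth container slide in one tangential direction. Proposition~\ref{PROP:SLIDE} provides approximate solutions which join given states in this way. For $d=3$ it follows from \cite{HLZZ}. For $d=2$ we prove it in the Appendix.

\item \textbf{Replacing a sliding wall by a vibrating rippled wall.}
This is the central step. For finitely many sliding motions, Theorem~\ref{THM:RIP} constructs a single rigid wall, close to the original one, which reproduces each of them when it is vibrated suitably.
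\end{itemize}

\subsection{Comments on the model and on the mechanism}

The terms $2\dot\vt Ku$ and $\ddot\vt Kx$ in \eqref{NS} are the Coriolis and Euler accelerations. The centrifugal acceleration is absorbed in the pressure, and so would be any translation of the container. The torque which produces the motion $\vt$ is determined afterwards by the balance of angular momentum.

A vibration of frequency $\delta^{-2}$ and velocity $\eps/\delta$ creates a Stokes layer of thickness $\delta$. Suppose that the wall has a sinusoidal ripple of wavelength $\delta$ and slope $\sigma$. If the vibration contains a frequency together with its double, the layer acquires a mean slip velocity of order $\eps^3\sigma^2/\delta$. This slip is cubic in the vibration, so that it can have either sign. It is of order one when $\delta=\eps^3\sigma^2$, which explains the exponent $1/2$. Moreover, ripples of different wavelengths respond to different frequencies. Hence a superposition of ripples acts like a family of independent actuators, all driven by one signal.

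\subsection{Bibliographical remarks}

The theory of liquid-filled bodies goes back to Zhukovskii \cite{Zh}. For their free motion we refer to \cite{DGMZ}. Local controllability of a rigid body in a viscous fluid was proved in \cite{IT,BG} with a force acting in the fluid. Results with a control on the structure alone concern the one-dimensional Burgers equation \cite{CMRT,RRT} or simplified models with a deformable wall \cite{BT}.

For the Navier--Stokes equations in a fixed domain, global controllability was obtained in \cite{FI} with controls on the whole boundary, and in \cite{CMS} for slip walls. The problem of J.-L.~Lions for no-slip walls was solved very recently by Huang, Liu and Zhuo \cite{HLZ} and by Liao, L\"u, Wang and Zhang \cite{LLWZ}. In \cite{HLZZ}, boundary velocities along one prescribed line field are shown to suffice for $d=3$. These are the works closest to ours, and they also rely on oscillating boundary layers. Their controls, including the scalar ones, are arbitrary functions of space and time on the control region. In \eqref{NS} the control depends on time only, and its spatial profile is dictated by mechanics. Forces with finitely many fixed profiles are the subject of the Agrachev--Sarychev theory \cite{AS,Sh}. That method generates new directions by the inviscid nonlinearity. It does not apply to \eqref{NS}, since an ideal fluid at rest responds to any $\vt$ with a multiple of one fixed field, see \eqref{ID:G}.

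Mean flows induced by oscillations are known as steady streaming \cite{Ri}. Streaming over a wavy wall was computed in \cite{Ly}, and pumping by vibrating sawtooth walls in \cite{Yu}. The fact that two-frequency oscillations pump at third order in the amplitude is reported in \cite{LGR}. Our expansions are related to the derivation of wall laws \cite{JM}. The idea that oscillating tangential data create an effective normal flux, which we use in the Appendix, appears in \cite{HLZZ}.

\section{Function spaces and preliminaries}\label{SEC:PRE}

The substitution $u\mapsto\nu^{-1}u(\cdot,t/\nu)$, $\vt\mapsto\vt(t/\nu)$ allows us to take $\nu=1$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the product of $L^2$, and $\otimes$ for algebraic tensor products. Standard facts on the Stokes and Navier--Stokes equations are taken from \cite{Ga,Te}.

For a bounded open set $D$, let $\mathcal V(D)$ be the space of solenoidal test fields. Its closures in $L^2$ and $H^1$ are $H(D)$ and $V(D)$, the latter with the norm $\|\nabla w\|$. These fields are extended by zero. Thus $D\subset\Omega$ implies $V(D)\subset V(\Omega)$, and the restriction $V(\Omega)'\to V(D)'$ has norm at most one. The \emph{residual} of a field $U$ is
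\[
\RR_\vt(U):=\partial_tU+(U\cdot\nabla)U+2\dot\vt KU+\ddot\vt Kx-\Delta U .
\]
It is measured in $V(D)'$, where gradients vanish. A \emph{Leray--Hopf solution} is a field $u\in C_w([0,T];H(D))\cap L^2(0,T;V(D))$ with $\RR_\vt(u)=0$, $u(0)=u_0$ and
\[
\tfrac12\|u(t)\|^2+\int_0^t\|\nabla u\|^2\le\tfrac12\|u_0\|^2-\int_0^t\ddot\vt\,(Kx,u)\qquad\text{for all }t\in[0,T].
\]
It exists for all $u_0\in H(D)$ and all smooth $\vt$, and it is unique if $d=2$.

Throughout, $\Omega$ is a bounded connected domain with $C^\infty$ boundary $\Gamma$, simply connected if $d=2$. We denote by $n$ the inward normal and by $y$ the distance to $\Gamma$. Points of a collar of $\Gamma$ are written as $x=x'+yn(x')$. We fix a cut-off function $\chi_0(y)$ which is supported in the collar and equals one near $\Gamma$.

We say that a time-dependent field $U$ satisfies $F(\beta,\Lambda)$ on $D\subset\Omega$ if
\[
\int_D|\nabla U(t)|\,|w|^2\le\beta\|\nabla w\|^2+\Lambda\|w\|^2\qquad\text{for all $t$ and all }w\in H^1_0(D).
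\]
The constants add when fields are added. The inequalities of Sobolev and Hardy give
\begin{equation}\label{FORM}
F(CM,0)\quad\text{if}\quad\sup_t\|\nabla U(t)\|\le M\quad\text{or}\quad y^2|\nabla U|\le M,
\end{equation}
with $C=C(\Omega)$. In the first case, interpolation of the $L^4$-norm also gives $F(\beta,\Lambda)$ for every $\beta>0$, with $\Lambda=\Lambda(\beta,M)$.

Let $\pi_0$ be harmonic in $\Omega$ with $\partial_n\pi_0=Kx\cdot n$, and set
\[
g:=\nabla\pi_0-Kx .
\]
This field is smooth, solenoidal, harmonic and tangent to $\Gamma$. With $(\nabla v)_{ij}=\partial_jv_i$ and $\Sk(v):=\nabla v-(\nabla v)^T$, we have $\Sk(g)=-2K$ and $(v\cdot\nabla)v=\Sk(v)v+\frac12\nabla|v|^2$. Hence, modulo gradients,
\begin{equation}\label{ID:G}
\RR_\vt(\dot\vt g+v)=\partial_tv+\Sk(v)(v+\dot\vt g)-\Delta v .
\end{equation}

\begin{lem}\label{LEM:PH}
There are a nonempty relatively open set $\Gamma_0\subset\Gamma$ and a smooth function $\phi$ near $\overline{\Gamma_0}$ such that, on $\overline{\Gamma_0}$,
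\[
\xi:=\nabla_\Gamma\phi\ne0\qquad\text{and}\qquad g=h\,\ee,\quad\text{where }\ee:=\xi/|\xi|\text{ and }h\neq0 .
\]
If $d=2$, we take $\Gamma_0=\Gamma$, and $\phi$ has values in $\T=\R/2\pi\mathbb Z$.
\end{lem}

\begin{proof}
If $d=2$, the stream function of $g$ vanishes on $\Gamma$ and has a constant nonzero Laplacian. Thus $g\ne0$ on $\Gamma$ by Hopf's lemma, and we take $\phi$ proportional to arclength. If $d=3$, the harmonic field $g\not\equiv0$ cannot vanish on all of $\Gamma$. Near a point of $\Gamma$ where $g\neq0$, we take for $\phi$ a first integral of $n\times g$ with nonzero gradient.
\end{proof}

\section{Stability under fast vibrations}

\begin{prop}\label{PROP:STAB}
For all $T,\Lambda>0$ there are $c_0,C_0>0$, depending only on $\Omega,K,T,\Lambda$, with the following property. Let $D\subset\Omega$ be open, and let $\vt\in C_c^\infty(0,T)$, $U\in C^1([0,T];V(D))$ and $A\ge1$ be such that
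\begin{equation}\label{HYP}
|U|+|\dot\vt|\le A,\qquad A|\vt|\le c_0,\qquad U-\dot\vt g\text{ satisfies }F(\tfrac12,\Lambda)\text{ on }D .
\end{equation}
Suppose that $u_0\in H(D)$ and $E:=\|u_0-U(0)\|+\|\RR_\vt(U)\|_{L^2(0,T;V(D)')}\le c_0$. Then every Leray--Hopf solution of \eqref{NS} on an interval $[0,\tilde T]\subset[0,T]$ satisfies $\|u(t)-U(t)\|\le C_0E$ for all $t\le\tilde T$.
\end{prop}

\begin{proof}
Set $w=u-U$, $f=\RR_\vt(U)$, $\tilde U=U-\dot\vt g$ and $M=\frac12(\nabla g+(\nabla g)^T)$. We test the equation of $u$ with $U$ and that of $U$ with $w$, and we use the energy inequality. Together with \eqref{HYP}, this gives
\begin{equation}\label{REL}
\tfrac12\|w(t)\|^2+\tfrac12\int_0^t\|\nabla w\|^2\le\tfrac12\|w(0)\|^2+\int_0^t\big(\Lambda\|w\|^2-\av{f,w}-\dot\vt\,(Mw,w)\big).
\end{equation}
To treat the last term, let $\Pi$ be the orthogonal projection of $L^2(D)$ onto the span of the Stokes eigenfunctions of $D$ with eigenvalues at most $A^2$. Set $q=(M\Pi w,\Pi w)$. Since $\|w-\Pi w\|\le A^{-1}\|\nabla w\|$, we have
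\[
|\dot\vt|\,|(Mw,w)-q|\le C\|w\|\,\|\nabla w\| .
\]
The function $q$ is absolutely continuous, and $\dot q=2\av{\partial_tw,\varphi}$ with $\varphi=\Pi M\Pi w$. Here $\|\varphi\|\le C\|w\|$, $\|\nabla\varphi\|\le CA\|w\|$ and
\[
\partial_tw=\Delta w-(U\cdot\nabla)w-(w\cdot\nabla)\tilde U-(w\cdot\nabla)w-\dot\vt(\nabla g+2K)w-f\quad\text{in }V(D)'.
\]
The Cauchy--Schwarz inequality with weight $|\nabla\tilde U|$ yields $|((w\cdot\nabla)\tilde U,\varphi)|\le C\|\nabla w\|\|\nabla\varphi\|$. We also have $|((w\cdot\nabla)w,\varphi)|\le C\|\nabla w\|^2\|\nabla\varphi\|$. For the terms with $U$ and $\dot\vt$ we use the bound $A$ and Poincar\'e's inequality. Therefore
\[
|\dot q|\le CA\|w\|\big(\|\nabla w\|+\|\nabla w\|^2+\|f\|_{V(D)'}\big).
\]
We now write $-\int_0^t\dot\vt q=-\vt(t)q(t)+\int_0^t\vt\dot q$ and take $c_0\le1$ so small that $|\vt q|\le\frac14\|w\|^2$. Then \eqref{REL} and Young's inequality give
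\[
\|w(t)\|^2+\int_0^t\|\nabla w\|^2\le C_1E^2+C_1\int_0^t\big(\|w\|^2+\|w\|\,\|\nabla w\|^2\big).
\]
In particular,
\[
\|w(t)\|^2\le Y(t):=C_1E^2+\int_0^t\big(C_1\|w\|^2+(C_1\|w\|-1)_+\|\nabla w\|^2\big).
\]
The function $Y$ is absolutely continuous, and $\dot Y\le C_1Y$ as long as $Y\le C_1^{-2}$. If $C_1c_0^2e^{C_1T}<C_1^{-2}$, it follows that $Y\le C_1e^{C_1T}E^2$ on $[0,\tilde T]$.
\end{proof}

\section{Control via sliding walls}

\begin{mydef}
Let $0<T'<T''$ and $\Lambda>0$. A \emph{sliding flow of type} $(T',T'',\Lambda)$ is a solenoidal field $\bar u\in C^\infty(\overline\Omega\times[0,T''])$ which satisfies $F(\frac14,\Lambda)$ on $\Omega$ and
\[
\bar u|_\Gamma=b\,\ee\qquad\text{with }b\in C_c^\infty(\Gamma_0)\otimes C_c^\infty(0,T').
\]
\end{mydef}

\begin{prop}\label{PROP:SLIDE}
Let $u_0,u_1\in V(\Omega)$ and $T,\rho>0$. There are $T'<T<T''$, $\Lambda>0$ and sliding flows $\bar u_m$, $m\in\N$, of type $(T',T'',\Lambda)$ such that
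\begin{equation}\label{PLAN}
\|\bar u_m(0)-u_0\|+\|\RR_0(\bar u_m)\|_{L^2(0,T'';V(\Omega)')}\to0,\qquad\sup_{[T',T'']}\|\bar u_m-u_1\|\le\rho .
\end{equation}
\end{prop}

The case $d=2$ is proved in the Appendix. For $d=3$ we use the following special case of \cite[Theorems~1.1 and~1.2]{HLZZ}. A solution is called \emph{free} if it solves \eqref{NS} in $\Omega$ with $\vt=0$, and \emph{strong} if it belongs to $\mathcal E=H^1_tL^2_x\cap L^2_tH^2_x$.

\begin{thm}[Huang, Liu, Zhang, Zhuo]\label{THM:HLZZ}
Let $d=3$, and let $\ee$ be a smooth unit tangent field on a nonempty open set $\Gamma_0\subset\Gamma$. Let $u_0\in V(\Omega)$, $0<t_1<t_2$, and let $u^*$ be a smooth free solution on $[0,t_2]$. Then the unforced Navier--Stokes equations have a strong solution on $[0,t_2]$ with $u(0)=u_0$, $u=u^*$ on $[t_1,t_2]$, and $u|_\Gamma=b\,\ee$, where $b$ has compact support in $\Gamma_0\times(0,t_1)$.
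\end{thm}

\begin{proof}[Proof of Proposition~\ref{PROP:SLIDE} for $d=3$]
Choose $t_*<T/3$ such that the free strong solution starting from $u_1$ exists on $[0,4t_*]$ and stays within distance $\rho/2$ of $u_1$. It is smooth up to the boundary for positive times. Let $u^*$ be its restriction to $[t_*,4t_*]$, shifted to the interval $[T-2t_*,T+t_*]$. Set $T'=T-t_*$ and $T''=T+t_*$. We apply Theorem~\ref{THM:HLZZ} twice: first to reach the zero solution before the time $T-2t_*$, and then to reach $u^*$ at the time $T'$. This gives a strong solution $u$ on $[0,T'']$ whose trace $b\,\ee$ has compact support in $\Gamma_0\times(0,T')$.

It remains to regularize $u$. After reflection at the end points and mollification in time, it belongs to $C^\infty_tH^2_x$. We split it into the Stokes lifting of its trace and a remainder with values in $H^2\cap V(\Omega)$. We approximate $b$ in $C^1_tH^{3/2}(\Gamma)$ by elements of $C_c^\infty(\Gamma_0)\otimes C_c^\infty(0,T')$, and we truncate the Stokes eigenfunction expansion of the remainder. The resulting smooth fields converge to $u$ in $\mathcal E\hookrightarrow C_tH^1_x$. This implies \eqref{PLAN}, and also $F(\frac14,\Lambda)$ with a common $\Lambda$.
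\end{proof}

\section{The boundary layer over a rippled wall}\label{SEC:CELL}

We fix an integer $r\ge3$ and set
\[
N=2r+3,\qquad\sigma=\eps^r,\qquad\delta=\eps^N=\eps^3\sigma^2 .
\]
The parameter $\eps$ tends to zero through values with $1/\delta\in\N$. The fast variables are
\begin{equation}\label{FAST}
\theta=\phi(x')/\delta,\qquad\tau=t/\delta^2,\qquad z=y/\delta .
\end{equation}
A \emph{profile} is a trigonometric polynomial in $(\theta,\tau)\in\T^2$ whose coefficients are smooth functions of $(x',t,z)\in\Gamma\times[0,T'']\times[0,\infty)$. We require that they decay faster than any power of $z$, together with all their derivatives, and that the $\theta$-dependent modes have compact support in $\Gamma_0$. Averages are denoted by $\av\cdot_\theta$ and $\av\cdot_\tau$, and primes on functions denote $z$-derivatives. We set
\[
\nabla_*=\xi\,\partial_\theta+n\,\partial_z,\qquad\Delta_*=|\xi|^2\partial_\theta^2+\partial_z^2,\qquad\Delta_\kappa=\partial_z^2-\kappa^2,\qquad\lambda_s=\sqrt{\ii s},
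\]
where roots have positive real part.

For $\kappa\neq0$ and $s\in\R$, the operator $\Delta_\kappa^2-\ii s\Delta_\kappa$ is coercive on $H^2_0(0,\infty)$, since
\begin{equation}\label{COER}
\Re\av{(\Delta_\kappa^2-\ii s\Delta_\kappa)f,\bar f}=\|f''\|^2+2\kappa^2\|f'\|^2+\kappa^4\|f\|^2 .
\end{equation}
Its characteristic roots $\pm\kappa$ and $\pm\sqrt{\kappa^2+\ii s}$ have nonzero real parts. Hence, for a rapidly decaying right-hand side and given $f(0)$, $f'(0)$, there is a unique rapidly decaying solution. It depends smoothly on all parameters.

\subsection{The linear cell problem}

\begin{lem}\label{LEM:LIN}
Let $F$ and $B$ be vector-valued profiles and let $G$ be a scalar profile. There are profiles $W$ and $P$ such that
\[
\partial_\tau W-\Delta_*W+\nabla_*P=F,\qquad\nabla_*\cdot W=G,\qquad(W-B)|_{z=0}=R_0(x',t)+R_1(x',t,\tau)\,n,
\]
where $R_0$ is a vector and $R_1$ is a scalar with $\av{R_1}_\tau=0$.
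\end{lem}

\begin{proof}
We consider one mode $e^{\ii(k\theta+l\tau)}$. Let first $k\ne0$ and $\kappa=k|\xi|$. We reduce to $G=0$, $B=0$ by subtracting a field with the given divergence and trace. For such a field, choose $W_n$ with $W_n(0)=B_n(0)$ and $W_n'(0)=G(0)-\ii\kappa B_\ee(0)$, and set $W_\ee=(G-W_n')/(\ii\kappa)$. After this reduction, the components along $\ee$ and $n$ derive from a stream function, which is found by \eqref{COER}. The pressure is read off from the $\ee$-component of the equation. If $d=3$, the third component solves a Dirichlet problem for $\ii l-\Delta_\kappa$. Thus the boundary condition $W=B$ is met exactly.

If $k=0$, we set $W_n=-\int_z^\infty G$ and obtain $P$ by integrating the normal equation from infinity. The tangential part solves $(\ii l-\partial_z^2)W_{\tan}=F_{\tan}$. Its trace can be prescribed if $l\ne0$. If $l=0$, we integrate twice from infinity. The remaining mismatch has the stated form.
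\end{proof}

\subsection{The effective slip velocity}

A \emph{texture} and a \emph{signal} are finite real sums
\[
\eta(x',\theta)=\sum_ja_j(x')(1+\cos k_j\theta),\qquad S(t,\tau)=\sum_{l\in\mathbb Z\setminus\{0\}}S_l(t)e^{\ii l\tau},
\]
with distinct positive integers $k_j$, with $0\le a_j\in C_c^\infty(\Gamma_0)$, and with $S_l\in C_c^\infty(0,T')$. We write $\kappa_j=k_j|\xi|$.

The slip is described by the following universal function. For real $s\neq0$, let $\mu_s=\sqrt{1+\ii s}$ and
\[
\UU_s=1-e^{-\lambda_sz},\qquad f_s=-\lambda_s\frac{e^{-z}-e^{-\mu_sz}}{\mu_s-1},\qquad\zeta=ze^{-z}.
\]
With $L_s=\Delta_1^2-\ii s\Delta_1:H^2_0\to H^{-2}$, we define for nonzero $s_1,s_2,s_3$ with sum zero
\begin{equation}\label{DEF:T}
\begin{gathered}
\mathcal T(s_1,s_2,s_3)=\frac12\int_0^\infty G_{s_3}\,L_{s_1+s_2}^{-1}F_{s_1,s_2}\,dz,\\
F_{s_1,s_2}=\UU_{s_1}\Delta_1f_{s_2}-\UU_{s_1}''f_{s_2},\qquad G_s=\UU_s\Delta_1\zeta+2\UU_s'\zeta'+2f_s' .
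\end{gathered}
\end{equation}

\begin{lem}\label{LEM:SLIP}
For a texture $\eta$ and a signal $S$, set
\begin{equation}\label{BEFF}
b_{\rm eff}=h^3\sum_ja_j^2\sum_{l_1+l_2+l_3=0}S_{l_1}S_{l_2}S_{l_3}\,\mathcal T\Big(\frac{l_1}{\kappa_j^2},\frac{l_2}{\kappa_j^2},\frac{l_3}{\kappa_j^2}\Big).
\end{equation}
There are profiles $W_j,P_j$, $1\le j\le N$, which vanish at those times where $S$ vanishes, such that $(W,P)=\sum_{j=1}^N\eps^j(W_j,P_j)$ satisfies, modulo $\eps^{N+1}$,
\begin{equation}\label{FROZEN}
\begin{gathered}
\partial_\tau W+((\eps Sg+W)\cdot\nabla_*)W+\nabla_*P=\Delta_*W,\qquad\nabla_*\cdot W=0,\\
\eps Sg+\delta\,b_{\rm eff}\,\ee+W|_{z=\sigma\eta}=0 .
\end{gathered}
\end{equation}
Here $g=g(x')$, and the last equation is understood by Taylor expansion at $z=0$.
\end{lem}

\begin{proof}
The variables $x'$ and $t$ are parameters. We regard $\eps$ and $\sigma$ as independent formal variables and work modulo $\eps\sigma^3$, which suffices because $3r+1\ge N+1$. The equations are invariant under translations in $z$. Replacing $z$ by $z-\sigma\av\eta_\theta$ at the end and expanding in $\sigma$, we may therefore assume that $\eta=\sum_ja_j\cos k_j\theta$.

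\textit{Step 1: The expansion.}
The term of order $\sigma^0$ in $W$ is the Stokes layer $-\eps g\sum_lS_le^{\ii l\tau-\lambda_lz}$, which is defined on all of $\Gamma$. All other terms will contain a factor $a_j$, so let $x'\in\Gamma_0$. With $X=\theta/|\xi|$, we seek the total velocity in the form $\psi_z\ee-\psi_Xn$, where
\begin{equation}\label{VORT}
(\Delta_*^2-\partial_\tau\Delta_*)\psi=\psi_z\Delta_*\psi_X-\psi_X\Delta_*\psi_z,\qquad\psi_z=\psi_X=0\quad\text{at }z=\sigma\eta .
\end{equation}
We take $\psi=\psi_0+\sigma\psi_1+\sigma^2\psi_2$ with $\psi_0'=\UU:=\eps h\sum_lS_le^{\ii l\tau}\UU_l$. The boundary conditions at $z=0$ become
\[
\psi_{1,X}=0,\qquad\psi_{1,z}=-\eta\UU',\qquad\psi_{2,X}=\eta\eta_X\UU',\qquad\psi_{2,z}=-\eta\psi_{1,zz}-\tfrac12\eta^2\UU'' .
\]

At order $\sigma$ we have $\psi_1=\sum_ja_j\Re(\varphi\,e^{\ii\kappa_jX})$. Here $\varphi$ depends on $\kappa=\kappa_j$ and solves
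\[
\mathsf L\varphi=\ii\kappa\,\mathsf B\varphi,\qquad\varphi(0)=0,\quad\varphi'(0)=-\UU'(0),
\]
where $\mathsf L=\Delta_\kappa^2-\partial_\tau\Delta_\kappa$ and $\mathsf B=\UU\Delta_\kappa-\UU''$. The formal solution is $\varphi=\sum_{m\ge1}(\ii\kappa)^{m-1}\varphi_m$. The function $\varphi_1$ carries the boundary data and solves $\mathsf L\varphi_1=0$, while $\mathsf L\varphi_{m+1}=\mathsf B\varphi_m$ with zero boundary data. Each $\varphi_m$ is real and homogeneous of degree $m$ in $\eps$.

At order $\sigma^2$, the $X$-dependent modes of $\psi_2$ are found by the same recursion. This is possible since $\eta\eta_X$ has zero mean. For the mean velocity $\mathsf w=\av{\psi_{2,z}}_\theta$, it suffices to solve
\[
\mathsf w''-\partial_\tau\mathsf w=-\av{\psi_{1,z}\psi_{1,X}}_\theta'
\]
with the prescribed value $\mathsf w(0)$. The $\tau$-dependent modes of $\mathsf w$ can be chosen rapidly decaying. Since $\av{\UU}_\tau=0$, the bounded solution for the mean mode converges rapidly to
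\begin{equation}\label{DEF:C}
c=-\frac12\sum_ja_j^2\Big(\Re\av{\varphi''(0)}_\tau+\kappa_j\int_0^\infty\Im\av{\varphi'\bar\varphi}_\tau\,dz\Big).
\end{equation}

We set $W=(\psi_z-\eps hS-\sigma^2c)\ee-\psi_Xn$. By \eqref{VORT}, the field $F=\partial_\tau W+((\eps Sg+W)\cdot\nabla_*)W-\Delta_*W$ is curl-free in $(X,z)$ modulo $\eps\sigma^3$. Hence $P=\int_z^\infty F\cdot n$ is a pressure. This proves \eqref{FROZEN} with $\sigma^2c$ in place of $\delta b_{\rm eff}$. It remains to show that $c=\eps^3b_{\rm eff}+O(\eps^4)$.

\textit{Step 2: Computation of $c$.}
We have $\av{\varphi_1}_\tau=0$, and the $\varphi_m$ are real. Modulo $\eps^4$, the bracket in \eqref{DEF:C} therefore equals
\[
-\kappa^2\av{\varphi_3''(0)}_\tau+\kappa^2\int_0^\infty\av{\varphi_2'\varphi_1-\varphi_1'\varphi_2}_\tau
=-\kappa^2\Big(\av{\varphi_3''(0)}_\tau+2\int_0^\infty\av{\varphi_1'\varphi_2}_\tau\Big).
\]
We multiply $\Delta_\kappa^2\av{\varphi_3}_\tau=\av{\mathsf B\varphi_2}_\tau$ by $\zeta_\kappa=ze^{-\kappa z}$ and integrate by parts. As $\Delta_\kappa^2\zeta_\kappa=0$, this gives
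\[
\av{\varphi_3''(0)}_\tau=\int_0^\infty\av{\varphi_2\,(\UU\Delta_\kappa\zeta_\kappa+2\UU'\zeta_\kappa')}_\tau .
\]
Consequently,
\[
c=\sum_j\frac{a_j^2\kappa_j^2}2\int_0^\infty\av{\varphi_2\,(\UU\Delta_{\kappa_j}\zeta_{\kappa_j}+2\UU'\zeta_{\kappa_j}'+2\varphi_1')}_\tau\,dz+O(\eps^4).
\]
We pass to the variables $\kappa z$ and $\kappa^2\tau$. Then $\varphi_2$, the expression in parentheses and $dz$ acquire the factors $\kappa^{-2}$, $\kappa$ and $\kappa^{-1}$. The frequency $l$ becomes $s=l/\kappa^2$, and the corresponding mode of $\varphi_1$ becomes $\eps hS_lf_s$. Expanding in Fourier modes, we arrive at \eqref{BEFF}.
\end{proof}

\subsection{Selection of the slip by the frequencies}

For $s>0$ we define
\[
\mathfrak m(s)=-2\Re\big(\mathcal T(s,s,-2s)+\mathcal T(s,-2s,s)+\mathcal T(-2s,s,s)\big).
\]

\begin{lem}\label{LEM:M}
The function $\mathfrak m$ is smooth and bounded on $(0,\infty)$, and $s^{-3/2}\mathfrak m(s)\to\frac{15}{16}$ as $s\to0$.
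\end{lem}

\begin{proof}
By \eqref{COER}, the operators $L_s^{-1}:H^{-2}\to H^2_0$ are uniformly bounded, and they depend smoothly on $s\in\R$. This gives the smoothness. Let $(s_1,s_2,s_3)$ be a permutation of $(s,s,-2s)$.

For $s\ge1$, the quotients $|\lambda_{s_i}/(\mu_{s_i}-1)|=|(\mu_{s_i}+1)/\lambda_{s_i}|$ are bounded. Thus
\[
|F_{s_1,s_2}|+|G_{s_3}|\le C\big(e^{-z}+s\,e^{-\sqrt{s/2}\,z}\big).
\]
Since $|f(z)|\le z^{3/2}\|f''\|$ for $f\in H^2_0$, both functions are bounded in $H^{-2}$. Hence $\mathfrak m$ is bounded on $[1,\infty)$.

As $s\to0$, the functions $\UU_s/\lambda_s$ converge pointwise to $z$ together with their derivatives, and they grow at most linearly. Likewise $f_s/\lambda_s\to-\zeta$ with all derivatives, under the majorant $C(1+z)e^{-z}$. Using $z\Delta_1\zeta=-2\zeta$, we obtain in $L^2$
\[
\frac{F_{s_1,s_2}}{\lambda_{s_1}\lambda_{s_2}}\to2\zeta,\qquad\frac{G_{s_3}}{\lambda_{s_3}}\to-2\zeta .
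\]
One checks that $L_0^{-1}\zeta=(z^3/24+z^2/8)e^{-z}$, so that $\int_0^\infty\zeta L_0^{-1}\zeta=5/64$. Moreover, $\lambda_{s_1}\lambda_{s_2}\lambda_{s_3}=(1+\ii)s^{3/2}$. Therefore $s^{-3/2}\mathcal T(s_1,s_2,s_3)\to-\frac5{32}(1+\ii)$, and the claim follows.
\end{proof}

\begin{lem}\label{LEM:TUNE}
Let finitely many functions $b\in C_c^\infty(\Gamma_0)\otimes C_c^\infty(0,T')$ be given, where $T'$ may depend on $b$. There is one texture such that each of them equals $b_{\rm eff}$ for a signal supported in $(0,T')$.
\end{lem}

\begin{proof}
Choose $0\le\chi\in C_c^\infty(\Gamma_0)$ equal to one on the spatial supports of all $b$. Every element of $C_c^\infty(\Gamma_0)$ is a multiple of a difference of two smooth functions with values in $[1,2]$. Hence there are smooth $\beta_1,\dots,\beta_I:\Gamma_0\to[1,2]$ such that each $b$ has the form
\[
b=h^3\chi^2\sum_{i=1}^Ic_i(t)\beta_i(x'),\qquad c_i\in C_c^\infty(0,T').
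\]
By Lemma~\ref{LEM:M}, we can fix $k_0\in\N$ such that $s_0(x')=(k_0|\xi|)^{-2}$ satisfies $\inf_{\Gamma_0}\mathfrak m(s_0)>0$. For an integer $q\ge3$ and $1\le i,j\le I$, we set
\[
k_j=k_0q^j,\qquad\omega_i=q^{2i},\qquad M_{ij}(x')=q^{2(j-i)}\,\mathfrak m\big(q^{2(i-j)}s_0(x')\big).
\]
Since $|\mathfrak m(s)|\le C\min\{1,s^{3/2}\}$, we have $M=\mathfrak m(s_0)\,\mathrm{Id}+O(1/q)$ uniformly on $\Gamma_0$. For large $q$, the vector $\gamma=M^{-1}\beta$ is thus smooth and has positive components. We define $a_j=q^j\chi\sqrt{\gamma_j}$. As $\omega_i/\kappa_j^2=q^{2(i-j)}s_0$, it follows that
\begin{equation}\label{SEL}
\sum_ja_j^2\,\mathfrak m(\omega_i/\kappa_j^2)=q^{2i}\chi^2\beta_i .
\end{equation}

For a given $b$, let $\chi_1\in C_c^\infty(0,T')$ equal one on the supports of the $c_i$, and set
\[
S=2\sum_i\big(\chi_1(t)\cos\omega_i\tau-q^{-2i}c_i(t)\cos2\omega_i\tau\big).
\]
Because $q^2>4$, three frequencies of $S$ have sum zero only if they are a permutation of $\pm(\omega_i,\omega_i,-2\omega_i)$. Changing all signs conjugates $\mathcal T$. Hence \eqref{BEFF} and \eqref{SEL} give
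\[
b_{\rm eff}=h^3\sum_{i,j}q^{-2i}c_i\,a_j^2\,\mathfrak m(\omega_i/\kappa_j^2)=b. \qedhere
\]
\end{proof}

\section{Control via a vibrating rippled wall}

For a texture $\eta$ we define
\[
\Psi_\eps(x)=x+\delta\sigma\chi_0(y)\,\eta\big(x',\phi(x')/\delta\big)\,n(x'),\qquad\Omega_\eps=\Psi_\eps(\Omega).
\]
For $0\le\alpha<1$ we have
\begin{equation}\label{CLOSE}
\|\Psi_\eps-\mathrm{id}\|_{C^{1,\alpha}(\overline\Omega)}\le C\sigma\delta^{-\alpha}=C\eps^{r-\alpha(2r+3)} .
\end{equation}
For small $\eps$, the set $\Omega_\eps$ is a smooth subdomain of $\Omega$ with boundary $\{z=\sigma\eta\}$.

\begin{thm}\label{THM:RIP}
Let finitely many sliding flows be given. There is a texture with the following property. For each of these flows $\bar u$, of type $(T',T'',\Lambda)$, and for all small $\eps$, there are $\vt\in C_c^\infty(0,T')$ and a solenoidal field $U\in C^1([0,T''];W^{1,4}_0(\Omega_\eps))$ such that
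\begin{enumerate}
\item[(a)] $|\vt|\le C\eps\delta$ and $|U|+|\dot\vt|\le C\eps/\delta$;
\item[(b)] $U-\dot\vt g$ satisfies $F(\frac13,\Lambda)$ on $\Omega_\eps$;
\item[(c)] $\|\RR_\vt(U)-\RR_0(\bar u)\|_{L^2(0,T'';V(\Omega_\eps)')}\le C\eps$;
\item[(d)] $\|U(t)-\bar u(t)\|_{L^2(\Omega)}\le C\eps$ for $t=0$ and for $t\in[T',T'']$.
\end{enumerate}
The constant $C$ does not depend on $\eps$.
\end{thm}

\begin{proof}
We take the texture from Lemma~\ref{LEM:TUNE}. For a given $\bar u$, let $S$ be a signal with $\bar u|_\Gamma=b_{\rm eff}\,\ee$, and let $\Theta$ be its primitive in $\tau$ with zero mean. We set
\[
\vt(t)=\eps\delta\,\Theta(t,t/\delta^2),\qquad\text{so that}\qquad\delta\dot\vt=\eps S+\eps\delta^2\partial_t\Theta .
\]
The construction of $U$ has four steps.

\textit{Step 1: The interior flow.}
Let $\mathbb P$ be the Leray projector of $\Omega$. We consider fields $u^o=\dot\vt g+v$ of the form
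\begin{equation}\label{OUTER}
v=\bar v+\nabla\pi-\eps\delta\,\Theta\,\mathbb P(\Sk(\bar v)g),\qquad\bar v=\bar u+\sum_{j\ge1}\eps^j\bar v_j,\qquad\pi=\sum_{j\ge1}\eps^j\pi_j .
\end{equation}
The sums are finite, and all terms are smooth on $\overline\Omega\times[0,T'']$. The $\bar v_j(x,t)$ are solenoidal, and the $\pi_j(x,t,\tau)$ are harmonic in $x$ and trigonometric polynomials in $\tau$. Modulo gradients, the total time derivative of $v$ is
\[
\partial_t\bar u-\eps\delta^{-1}S\,\Sk(\bar v)g+O(\eps).
\]
On the other hand, $\Sk(v)=\Sk(\bar v)+O(\eps\delta)$ implies $\dot\vt\,\Sk(v)g=\eps\delta^{-1}S\,\Sk(\bar v)g+O(\eps^2)$. The large terms in \eqref{ID:G} thus cancel. For every choice of the $\bar v_j$ and $\pi_j$, we obtain
\begin{equation}\label{RES:OUT}
\RR_\vt(u^o)=\RR_0(\bar u)+O(\eps)\qquad\text{uniformly, modulo gradients.}
\end{equation}

\textit{Step 2: The boundary layer.}
Let $(W,P)=\sum_{j\ge1}\eps^j(W_j,P_j)$ be a finite sum of profiles, evaluated at \eqref{FAST}. In the collar we consider the errors
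\begin{align*}
E_1&=\delta^3\big(\RR_\vt(u^o+W/\delta)-\RR_\vt(u^o)\big)+\delta\nabla P\\
&=\delta^2(\partial_t-\Delta)W+((\delta u^o+W)\cdot\delta\nabla)W+(W\cdot\delta\nabla)(\delta u^o)+2\delta^2\dot\vt KW+\delta\nabla P,\\
E_2&=\delta\dvr W,\qquad\qquad E_3=(\delta u^o+W)|_{z=\sigma\eta}.
\end{align*}
On profiles, the physical derivatives $\delta^2\partial_t$ and $\delta\nabla$ act as $\partial_\tau+\delta^2\partial_t$ and as
\[
n\,\partial_z+J(x',y)\,(\xi\,\partial_\theta+\delta\nabla_\Gamma),
\]
where $J$ is smooth and $J(x',0)$ is the identity on tangent vectors. We expand $J$ and $u^o$ in powers of $y=\delta z$, and in $E_3$ we also expand at $z=0$. The errors then become formal power series in $\eps$, whose coefficients are profiles or, for $E_3$, traces of profiles. By Taylor's formula, if such a series vanishes modulo $\eps^j$, then the actual error is $O(\eps^j(1+z)^{-2})$. The same holds for its derivatives with respect to $(x',t,\theta,\tau,z)$.

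We take $(W_j,P_j)$ for $j\le N$ from Lemma~\ref{LEM:SLIP}. We have $W=O(\eps)$, $\delta\nabla=\nabla_*+O(\eps^N)$ and
\[
\delta u^o=\eps Sg(x')+\delta\,b_{\rm eff}\,\ee+O(\eps^{N+1})
\]
as formal series. Hence \eqref{FROZEN} says that $E_1,E_2,E_3$ vanish modulo $\eps^{N+1}$.

\textit{Step 3: Higher orders.}
Suppose that the errors vanish modulo $\eps^j$ for some $j>N$. Adding the terms $W_j$, $P_j$, $\bar v_{j-N}$ and $\pi_{j-N}$ does not affect lower orders. It changes the coefficients of $\eps^j$ in $E_1,E_2,E_3$ by
\[
\partial_\tau W_j-\Delta_*W_j+\nabla_*P_j,\qquad\nabla_*\cdot W_j,\qquad W_j|_{z=0}+(\bar v_{j-N}+\nabla\pi_{j-N})|_\Gamma .
\]
We first choose $(W_j,P_j)$ by Lemma~\ref{LEM:LIN}. Then $E_1,E_2=O(\eps^{j+1})$ and $E_3=\eps^j(R_0+R_1n)+O(\eps^{j+1})$.

To see that this mismatch has no flux, we fix $t$ and $\tau$ as independent parameters and apply the divergence theorem to $\delta u^o+\chi_0W$ in $\Omega_\eps$. The divergence equals $\chi_0E_2/\delta$ up to a term smaller than any power of $\eps$. Its integral is therefore $O(\eps^{j+1})$. The normal and the area element of $\partial\Omega_\eps$ differ from those of $\Gamma$ by $O(\sigma)$. Dividing by $\eps^j$ and letting $\eps\to0$, we find $\int_\Gamma(R_0\cdot n+R_1)=0$. Averaging in $\tau$ shows that both summands have integral zero.

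We can thus choose a solenoidal $\bar v_{j-N}$ with trace $-R_0$, and a harmonic $\pi_{j-N}$ with $\partial_n\pi_{j-N}=-R_1$ and $\av{\pi_{j-N}}_\tau=0$. There remains the tangential trace $\nabla_\Gamma\pi_{j-N}=\sum_{l\ne0}B_le^{\ii l\tau}$. We cancel it by adding $-\sum_lB_le^{\ii l\tau-\lambda_lz}$ to $W_j$. This term solves the homogeneous cell equations, so all errors now vanish modulo $\eps^{j+1}$.

\textit{Step 4: Conclusion.}
We stop when the errors are $O(\delta^{10})$, and we set $U^0=u^o+\chi_0W/\delta$. Terms containing derivatives of $\chi_0$, or the factor $\chi_0(1-\chi_0)$, are smaller than any power of $\eps$. Hence $\RR_\vt(U^0)=\RR_\vt(u^o)+O(\delta^7)$ modulo gradients.

The field $U^0-\chi_0E_3/\delta$ vanishes on $\partial\Omega_\eps$. A space derivative costs a factor $\delta^{-1}$ and a time derivative a factor $\delta^{-2}$. Thus the divergence of this field is $O(\delta^6)$ in $C^1_tL^4_x$, and it has zero mean. The divergence has a right inverse with values in $W^{1,4}_0(\Omega_\eps)$ whose norm is bounded uniformly in $\eps$. Indeed, such an inverse exists on $\Omega$ by Bogovski\u\i's theorem, and the pulled-back operators $w\mapsto\operatorname{cof}(\nabla\Psi_\eps):\nabla w$ converge to $\dvr$ in norm by \eqref{CLOSE}. We obtain a solenoidal field $U$ with zero trace and
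\[
\|U-U^0\|_{C^1([0,T''];W^{1,4}(\Omega_\eps))}+\sup|U-U^0|\le C\delta^6 .
\]

Assertion (a) is now clear. Since $|\nabla U^0|\le C\delta^{-2}$, the last correction changes the residual by $O(\delta^4)$, and (c) follows from \eqref{RES:OUT}. We have $|\nabla(v-\bar u)|\le C\eps$ and
\[
|\nabla(\chi_0W/\delta)|\le C\eps\delta^{-2}(1+z)^{-2}\le C\eps y^{-2}.
\]
By \eqref{FORM}, the field $U-\dot\vt g-\bar u$ satisfies $F(C\eps,0)$, which gives (b). At the times occurring in (d), the functions $\dot\vt$ and $W_1,\dots,W_N$ vanish. Thus $|U-\bar u|\le C\eps$ in $\Omega_\eps$ at these times. As $|\Omega\setminus\Omega_\eps|\le C\delta$, this proves (d).
\end{proof}

\section{Controllability of generic containers}

We fix a smooth bounded connected domain $\Omega_*\subset\R^d$, simply connected if $d=2$. Let $\mathcal X$ be the set of embeddings in the Fr\'echet space $\bigcap_{\alpha<1/2}C^{1,\alpha}(\overline{\Omega_*};\R^d)$. This set is open, so it is a Baire space, and smooth embeddings are dense in it. What follows also holds, with the same proof, for the embeddings in $C^1(\overline{\Omega_*};\R^d)$.

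\begin{thm}\label{THM:MAIN}
Let $d\in\{2,3\}$, and let $K\ne0$ be skew-symmetric. There is a dense $G_\delta$ set $\mathcal G\subset\mathcal X$ such that every container $D=\Phi(\Omega_*)$ with $\Phi\in\mathcal G$ has the following property. For all $\nu,T,\rho>0$ and $u_0,u_1\in H(D)$, there are $\vt\in C_c^\infty(0,T)$ with $\sup|\vt|\le\rho$ and a Leray--Hopf solution $u$ of \eqref{NS} such that
\[
\|u(T)-u_1\|_{L^2(D)}\le\rho .
\]
If $d=2$ or $u_0\in V(D)$, then $\vt$ can be chosen such that this holds for every Leray--Hopf solution.
\end{thm}

\begin{proof}
We may assume $\nu=1$. For $m\in\N$, we call an open set $D$ \emph{$m$-controllable} if the following holds. For all $T\in[1/m,m]$ and all $u_0,u_1\in V(D)$ of norm at most $m$, there is $\vt\in C_c^\infty(0,T)$ with $|\vt|\le1/m$ such that every Leray--Hopf solution satisfies $\|u(T)-u_1\|\le1/m$. Let $\mathcal G_m$ be the interior of the set of all $\Phi\in\mathcal X$ for which $\Phi(\Omega_*)$ is $m$-controllable.

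We claim that $\mathcal G_m$ is dense. It suffices to approximate a smooth $\Phi\in\mathcal X$ in the norm of $C^{1,\alpha}$, for any given $\alpha<1/2$. We set $\Omega=\Phi(\Omega_*)$, and we choose $r\ge3$ with $r>\alpha(2r+3)$.

\textit{Step 1: Reduction to finitely many tasks.}
Let $B$ be the closed ball of radius $m$ in $V(\Omega)$. The set $\mathcal K=B\times B\times[1/m,m]$ is compact in $H(\Omega)^2\times\R$. Let $(u_0,u_1,T)\in\mathcal K$ and $\rho_m=1/(4m)$. Proposition~\ref{PROP:SLIDE} with $\rho=\rho_m$ provides $T'$, $T''$ and $\Lambda$. Let $c_0,C_0$ be the constants of Proposition~\ref{PROP:STAB} for $T''$ and $\Lambda$, and set $E_0=\frac13\min\{c_0,\rho_m/C_0\}$. We then choose a sliding flow $\bar u$ of this type with
\[
\|\bar u(0)-u_0\|+\|\RR_0(\bar u)\|_{L^2(0,T'';V(\Omega)')}\le E_0,\qquad\sup_{[T',T'']}\|\bar u-u_1\|\le\rho_m .
\]
The conditions
\begin{equation}\label{NBH}
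\|\tilde u_0-u_0\|<E_0,\qquad\|\tilde u_1-u_1\|<\rho_m,\qquad T'<\tilde T<T''
\end{equation}
define a neighbourhood of $(u_0,u_1,T)$. Finitely many of these neighbourhoods cover $\mathcal K$.

\textit{Step 2: An open set of $m$-controllable containers.}
We apply Theorem~\ref{THM:RIP} to the corresponding sliding flows. With $A=2C\eps/\delta$, assertion (a) gives $A|\vt|=O(\eps^2)$. We fix $\eps$ small. Since $\Omega_\eps$ is smooth, each field $U$ can be approximated in $C^1_tW^{1,4}_x$ by elements of $C^\infty([0,T''])\otimes\mathcal V(\Omega_\eps)$. For each of the finitely many triples we thus obtain a pair $(\vt,U)$ which satisfies \eqref{HYP} on $\Omega_\eps$, as well as $|\vt|\le1/m$ and
\[
\|U(0)-u_0\|+\|\RR_\vt(U)\|_{L^2(0,T'';V(\Omega_\eps)')}\le2E_0,\qquad\sup_{[T',T'']}\|U-u_1\|\le2\rho_m .
\]
All these fields $U$ are supported in one compact set $Z\subset\Omega_\eps$.

Every open set $D$ with $Z\subset D\subset\Omega_\eps$ is $m$-controllable. Indeed, a triple $(\tilde u_0,\tilde u_1,\tilde T)$ as in the definition belongs to $\mathcal K$, so it satisfies one of the conditions \eqref{NBH}. The corresponding $\vt$ is supported in $(0,\tilde T)$. Proposition~\ref{PROP:STAB} applies on $D$ with $E\le3E_0$, and it yields
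\[
\|u(\tilde T)-\tilde u_1\|\le3C_0E_0+2\rho_m+\rho_m\le1/m .
\]

The embeddings $\tilde\Phi$ with $Z\subset\tilde\Phi(\Omega_*)$ and $\tilde\Phi(\overline{\Omega_*})\subset\Omega_\eps$ form an open set, which is therefore contained in $\mathcal G_m$. It contains $\Psi_\eps\circ(\mathrm{id}+s\chi_0n)\circ\Phi$ for all small $s>0$. Hence $\Psi_\eps\circ\Phi$ lies in the closure of $\mathcal G_m$. By \eqref{CLOSE}, $\Psi_\eps\circ\Phi\to\Phi$ in $C^{1,\alpha}$ as $\eps\to0$, and the claim is proved.

\textit{Step 3: General data.}
By Baire's theorem, $\mathcal G=\bigcap_m\mathcal G_m$ is dense. Let $\Phi\in\mathcal G$. Since $V(D)$ is dense in $H(D)$, the assertion holds for $u_0\in V(D)$ and all $u_1\in H(D)$. If $u_0\in H(D)$, we follow a Leray--Hopf solution with $\vt=0$ up to a time $t_0<T$ at which $u(t_0)\in V(D)$, and we apply the previous case on $[t_0,T]$. The energy inequalities on the two intervals add up, so the concatenation is a Leray--Hopf solution. For $d=2$ it is the only one.
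\end{proof}

\begin{remark}\label{REM:END}
(a) The theorem does not hold for all containers. Let $d=2$, and let $D$ be invariant under a nontrivial rotation about the origin. By uniqueness, every flow produced from rest has the same symmetry, so it stays in a proper closed subspace of $H(D)$.

(b) Since $\mathcal G_m$ is open and dense, smooth containers which are $m$-controllable are dense in $\mathcal X$ for each $m$. We do not know whether a single container of class $C^\infty$ can be $m$-controllable for all $m$. We also make no claim about exact controllability or about the size of $\dot\vt$.
\end{remark}

\section{Appendix: sliding walls in two dimensions}

We prove Proposition~\ref{PROP:SLIDE} for $d=2$. We first allow fluid to cross the wall. We then remove the normal velocity in many small portions, each of which is carried along the wall by a thin travelling wave. The layers are superposed by means of Hardy's inequality, as in the classical Leray--Hopf extension \cite{Ga}. We write $\nabla^\perp=(\partial_2,-\partial_1)$, and we orient the arclength $s$ such that $(s,y)$ is positively oriented.

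\begin{lem}\label{LEM:FLUX}
For every $\beta>0$ there is $q_0>0$ with the following property. Let $u$ be smooth and solenoidal on $\overline\Omega\times[0,T'']$, and let $Q\in C_c^\infty(\Gamma\times(0,T'))$ satisfy $|Q|\le q_0$. Then, along a sequence $\delta\to0$, there are $\Xi_\delta\in C_c^\infty(\overline\Omega\times(0,T'))$ with $\partial_s\Xi_\delta=\partial_sQ$ on $\Gamma$ and
\[
y^2|\nabla^2\Xi_\delta|\le\frac\beta{1+y/\delta}+C\delta,\qquad\|\RR_0(u+\nabla^\perp\Xi_\delta)-\RR_0(u)\|_{L^2(0,T'';V(\Omega)')}\le C\delta^{1/2}.
\]
\end{lem}

\begin{proof}
\textit{Step 1: Travelling waves.}
On $\T\times(0,\infty)$, with variables $(\theta,z)$, we consider
\[
\mathcal N(\psi):=\Delta^2\psi+\tfrac{15}8\Delta\psi_\theta-\psi_z\Delta\psi_\theta+\psi_\theta\Delta\psi_z=0 .
\]
Let $Y^j=e^{-\gamma z}H^j$. Let $Y_0^{j+4}$ consist of those $\psi\in Y^{j+4}$ for which $\psi-\av\psi_\theta$ and its $z$-derivative vanish at $z=0$. For small $\gamma>0$, the linear part of $\mathcal N$ is an isomorphism $Y_0^{j+4}\to Y^j$ for all $j\ge0$. Indeed, on $\theta$-independent functions it is $\partial_z^4$, which is inverted by integration from infinity. On functions with zero mean it is coercive in $H^2_0$. Coercivity persists under conjugation with a small exponential weight, and elliptic regularity applies. We use two such weights, $\gamma_0$ and $\gamma_0/2$.

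Set $\mu=(5-3\ii)/4$ and $f=e^{-z}-e^{-\mu z}$. As $\mu^2=1-\frac{15}8\ii$, the function $\Re(fe^{\ii\theta})$ solves the linear equation. For small $|a|$, the implicit function theorem gives solutions
\[
\psi^a=a\Re(fe^{\ii\theta})+O(a^2)
\]
of $\mathcal N(\psi)=0$ with remainder in $Y^4_0$. Moreover, $\mathcal N'(\psi^a):Y_0^4\to Y^0$ is invertible. The nonlinearity maps $Y^{j+4}$ into $Y^{j+1}$. By bootstrapping, these statements hold for all $j$ on one interval of $a$, and $\psi^a$ depends smoothly on $a$ in each $Y^j$.

The trace of $\psi^a$ is a constant $q(a)$. Averaging the equation gives $\av{\psi^a}_\theta''=-\av{\psi^a_z\psi^a_\theta}_\theta$, and thus
\[
q(a)=-\frac{a^2}2\int_0^\infty z\Im(f'\bar f)\,dz+O(a^3)=-\frac{a^2}{50}+O(a^3).
\]
Here the integral equals $\Im\frac{\mu-1}{(1+\mu)^2}-\frac{\Im\mu}{4(\Re\mu)^2}=-\frac2{25}+\frac3{25}$. We fix $a_*>0$ so small that $q'(a_*)\ne0$ and $z^2(1+z)|\nabla^2\psi^a|\le\beta$ for $|a|\le2a_*$. Let $q^{-1}$ be the local inverse of $q$ at $a_*$. For sufficiently small $q_0$ we can define
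\[
a(s,t)=\chi_1(t)\,q^{-1}\big(q(a_*)+Q(s,t)\big)\in[0,2a_*],
\]
where $\chi_1\in C_c^\infty(0,T')$ has values in $[0,1]$ and equals one on the time support of $Q$. Then $q(a)-Q$ does not depend on $s$.

\textit{Step 2: The layer.}
Let $|\Gamma|/(2\pi\delta)\in\N$, $\theta=s/\delta-15t/(8\delta^2)$ and $z=y/\delta$. We set
\[
\Xi_\delta=\chi_0(y)\big(\psi^{a(s,t)}+\delta\psi_1-\delta\psi_1|_{z=0}\big),
\]
where $\psi_1(s,t,\cdot)\in\bigcap_jY_0^{j+4}$ is still to be chosen. The last summand does not depend on the fast variables. The trace of $\Xi_\delta$ is $q(a)$, and the bound on $\nabla^2\Xi_\delta$ follows from the choice of $a_*$.

Up to sign, the curl of the difference of the residuals is
\[
\Delta^2\Xi_\delta-\big(\partial_t+(u+\nabla^\perp\Xi_\delta)\cdot\nabla\big)\Delta\Xi_\delta-\nabla^\perp\Xi_\delta\cdot\nabla(\nabla^\perp\cdot u).
\]
We write it in the coordinates $(s,y)$ and expand the coefficients in $y=\delta z$. It takes the form
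\[
\chi_0\Big(\delta^{-4}\mathcal N(\psi^a)+\delta^{-3}\big(\mathcal N'(\psi^a)\psi_1-F\big)\Big)+O\big(\delta^{-2}e^{-\gamma_0z/4}+\delta\big).
\]
The function $F$ collects the contributions of the curvature, of $\partial_sa$ and of the transport by $u|_\Gamma$. It does not involve $\psi_1$. Each of its terms contains a derivative of $\psi^a$ and at most one factor $z$, so $F$ belongs to all $Y^j$ with the weight $\gamma_0/2$. We choose $\psi_1=\mathcal N'(\psi^a)^{-1}F$. The product of the remaining error with $y^2$ is then $O(\delta^{1/2})$ in $L^2(\Omega)$. Every element of $V(\Omega)$ has the form $\nabla^\perp\varphi$ with $\varphi\in H^2_0(\Omega)$, and $\|\varphi/y^2\|\le C\|\nabla^2\varphi\|$ by Hardy's inequality. This proves the estimate for the residual.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PROP:SLIDE} for $d=2$]
\textit{Step 1: A flow through the wall.}
Set $T_1=T-2t_*$, $T'=T-t_*$ and $T''=T+t_*$. Let $u^-$ be the free solution starting from $u_0$. Let $u^+$ equal $u_1$ for $t\le T_1$ and evolve freely afterwards. We take $t_*<T/2$ so small that $\|u^+-u_1\|\le\rho/2$ on $[0,T'']$. Both fields belong to $C([0,T''];V(\Omega))\cap H^1(0,T'';H(\Omega))$. In this space we approximate them by $u_m^\pm\in C^\infty([0,T''])\otimes\mathcal V(\Omega)$.

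Fix $\ell\in\R^2$ with $|\ell|>\operatorname{diam}\Omega$. Let $X_m$ be a smooth path which equals $0$ for $t\le T_1$ and $\ell$ for $t\ge T_1+1/m$. We define
\[
\hat u_m(x,t)=\dot X_m(t)+u_m^-(x-X_m(t),t)+u_m^+(x-X_m(t)+\ell,t).
\]
In $\Omega$, this field equals $u_m^-$ before the time $T_1$ and $u_m^+$ after the time $T_1+1/m$. On these intervals its residual tends to zero. The two translated fields have disjoint supports. By Galilean invariance, the residual in between is therefore the sum of the gradient $\ddot X_m$ and of translates of $\RR_0(u^\pm_m)$. Its norm in $V(\Omega)'$ is at most $C(1+\|\partial_tu_m^-\|+\|\partial_tu_m^+\|)$, and this tends to zero in $L^2(T_1,T_1+1/m)$. Hence $\hat u_m$ satisfies \eqref{PLAN} for large $m$. Since $\nabla\hat u_m$ is bounded in $L^\infty_tL^2_x$, these fields satisfy $F(\frac18,\Lambda)$ with a common $\Lambda$.

\textit{Step 2: Removal of the normal velocity.}
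By \eqref{FORM}, we can fix $\beta>0$ such that $y^2|\nabla W|\le2\beta$ implies $F(\frac1{10},0)$. Fix a large $m$, and let $\hat\psi$ be the stream function of $\hat u_m$ which vanishes at a fixed point of $\Gamma$. Its trace belongs to $C_c^\infty(\Gamma\times(0,T'))$. Choose $k\in\N$ such that $Q=-\hat\psi|_\Gamma/k$ satisfies $|Q|\le q_0$. We apply Lemma~\ref{LEM:FLUX} $k$ times with this $Q$, each time to the field obtained in the previous application. The final field is tangent to $\Gamma$. Its residual is arbitrarily close to that of $\hat u_m$ if the successive values of $\delta$ are small enough.

We can also keep $\sup y^2|\nabla W|<2\beta$, where $W$ is the sum of the layers added so far. To see this, suppose that the inequality holds, and add one more layer. Where $y\le\sqrt\delta$, the old layers contribute $O(\delta)$, because they are smooth, and the new one contributes at most $\beta+C\delta$. Where $y\ge\sqrt\delta$, the new layer contributes $O(\sqrt\delta)$. Thus the inequality persists for small $\delta$.

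The final field satisfies $F(\frac18+\frac1{10},\Lambda)$ and has a trace $b\,\ee$ with $b\in C_c^\infty(\Gamma\times(0,T'))$. We approximate $b$ in $C^\infty$ by finite sums of products and add the Stokes lifting of the difference. This yields a sliding flow $\bar u_m$ of type $(T',T'',\Lambda)$. It agrees with $\hat u_m$ at $t=0$ and on $[T',T'']$, and its residual can be made to differ from that of $\hat u_m$ by at most $1/m$. Hence \eqref{PLAN} holds.
\end{proof}

\end{document}
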